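# Learning observable POMDPs from polynomially many episodes in optimal quasipolynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Golowich, Moitra and Rohatgi asked whether $\gamma$-observable POMDPs can be learned in quasipolynomial time from only polynomially many episodes. We show that they can. For problems of size $n$, our learner runs in time $n^{O(\log n/\gamma)}$, matching their lower bound under the Exponential Time Hypothesis. This running time is new even for planning in a known model, where the best previous bound was $n^{O(\log n/\gamma^2)}$. The proof extends the finite-window method of Kara and Yüksel. A filter can need about $\gamma^{-2}$ steps to forget its prior, but we show that after about $\gamma^{-1}$ steps it remembers only $O(1/\gamma)$ real numbers.

## 1. Introduction

### 1.1 The model

An episode of a partially observable Markov decision process (POMDP) has steps $h=1,\dots,H$. At step $h$ the hidden state $s_h\in\mathcal S_h$ emits an observation $y_h\sim Q_h(\cdot\mid s_h)$. The agent sees $y_h$, receives a reward $R_h(y_h)\in[0,1]$, and chooses an action $a_h$. Then $s_{h+1}\sim T_{h,a_h}(\cdot\mid s_h)$. We regard $Q_h$ and $T_{h,a}$ as column-stochastic matrices.

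There are $A\ge2$ actions and $Y\ge2$ observations, and $S=\max_h|\mathcal S_h|$. The sets $\mathcal S_1$ and $\mathcal S_{H+1}$ are singletons that emit a fixed symbol $y_*$. This is the model of [2, 3], with the initial distribution absorbed into the first transition.

A policy is *$\varepsilon$-optimal* if its expected total reward is within $\varepsilon$ of the optimum $V^*$ over all history-dependent policies. Throughout, $0<\varepsilon,\delta\le1/2$ and $0<\gamma\le1$.

For $p\in\{1,2\}$, the POMDP is *$\gamma$-observable in $\ell_p$* if
$$\|Q_hv\|_p\ge\gamma\|v\|_p\qquad\text{for all $h$ and all $v$ with }\textstyle\sum_sv_s=0 .$$
Unqualified, "observable" means $p=1$, as in [2, 3, 5]. The case $p=2$ includes the undercomplete weakly revealing POMDPs of [7]. Either condition forces $S\le Y$. Nothing is assumed about the transitions.

### 1.2 Previous results

**Planning.** Golowich, Moitra and Rohatgi [2] proved exponential filter stability under observability. They deduced a planner with running time $H(AY)^{O(L)}$, where
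$$L=\min\{\gamma^{-4}\log(SH/\varepsilon),\ \gamma^{-2}\log^2(SH/\varepsilon)\}.$$
Dobson, Jog and Shiu [4] recently obtained time $(SAYH/\varepsilon)^{O(\gamma^{-2}\log(H/\varepsilon))}$, for both $p=1$ and $p=2$. In the other direction, under the Exponential Time Hypothesis (ETH) no planner runs in time
$$(SAYH)^{o(\gamma^{-1}\log(SAYH/\varepsilon))}\tag{1}$$
[2, Theorem 6.4]. This leaves a factor $1/\gamma$ open in the exponent.

**Learning.** Polynomially many episodes suffice if one has oracles for nonconvex optimistic planning [6, 7]. The oracle-free learner of [3] uses $(AY)^{O(L)}$ time *and episodes*, with $L$ as above and $SYH/(\varepsilon\gamma)$ inside the logarithms. After their Theorem 3.1, the authors ask whether there is an algorithm "which runs in quasipolynomial time yet only needs polynomially many samples". Cai, Liu, Oikonomou and Zhang [8] achieve this when the learner may see the hidden states during training.

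### 1.3 New results

**Theorem 1 (learning).** Given $A,Y,H,\gamma,\varepsilon,\delta$ and episodic access to an unknown $\gamma$-observable POMDP, one can find an $\varepsilon$-optimal policy with probability at least $1-\delta$ using
$$\operatorname{poly}(A,Y,H,1/\gamma,1/\varepsilon)\cdot\log(1/\delta)\ \text{ episodes}$$
and time $(AY)^{O(\gamma^{-1}\log(YH/\varepsilon))}\operatorname{polylog}(1/\delta)$.

**Theorem 2 (planning).** In a known $\gamma$-observable POMDP, a deterministic algorithm finds an $\varepsilon$-optimal policy in time $(AY)^{O(\gamma^{-1}\log(SH/\varepsilon))}$ times a polynomial in the input length.

**Theorem 3.** Both theorems hold under $\gamma$-observability in $\ell_2$, with the running times multiplied by $(YH/\varepsilon)^{O(1/\gamma^2)}$.

Theorem 1 answers the question of [3], and Theorem 2 matches (1). A learner can be run on a simulated model, so the time in Theorem 1 is also optimal in this sense under randomized ETH. To our knowledge, Theorem 3 gives the first quasipolynomial-time learner for $p=2$ and constant $\gamma$. In that setting the filter can take $\Omega(S)$ steps to forget its prior [4].

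With $n=AYH/\varepsilon$, $1/\gamma\le n$ and $p=1$, the comparison is as follows.

| | Best previous | This paper |
|---|---|---|
| Planning time | $n^{O(\log n/\gamma^2)}$ [4] | $n^{O(\log n/\gamma)}$ |
| Learning time | $n^{O(\min\{\log n/\gamma^4,\ \log^2n/\gamma^2\})}$ [3] | $n^{O(\log n/\gamma)}$ |
| Episodes used by that learner | same as its time [3] | $n^{O(1)}$ |
| Steps to forget the prior, to error $1/n$ | $O(\min\{\log n/\gamma^4,\ \log^2n/\gamma^2\})$ [2] | $O(\log n/\gamma^2)$, sharp |

The exponent in [4] contains no $\log S$, so that planner can still be faster when $\log S\gg\gamma^{-1}\log(H/\varepsilon)$. The polynomial in Theorem 1 has large degree, and we have not optimized it.

### 1.4 Method and credit

Kara and Yüksel [1] replace the belief by a finite object computed from the last window of observations and actions, and then run dynamic programming. Their key point is that the error only has to be small *in expectation under every policy*, and that filter stability supplies such a bound.

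In matrix terms, filter stability says that the forward operator of a window is, on average, close to rank one. We prove the corresponding statement for every rank (Theorem 4). Allowing rank $O(1/\gamma)$ shortens the window by a factor $1/\gamma$, and discretizing the remaining coordinates costs no more than enumerating the windows. The learner uses the same low-rank structure to make optimistic planning computable.

We also use the following ideas.

- A window supplemented by a few real numbers appears, through a different argument, in [4].
- Exterior powers were applied to filter stability by Atar and Zeitouni [9]. The normalization in Lemma 5 is Lewis's position [10].
- Value vectors are from Smallwood and Sondik [11], and plans are the sequence form of [12].
- Our labels are observable representations of value functions, as in Uehara et al. [13].
- Optimism combined with elimination by average Bellman error follows Jiang et al. [14]. Lemma 9 is a variant of the standard elliptical potential argument.

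## 2. Windows and plans

Let $D_{h,y}=\operatorname{diag}(Q_h(y\mid\cdot))$. A *window* from step $h$ to step $h'=h+L$ is a string $z=(y_h,a_h,\dots,y_{h'-1},a_{h'-1})$. Its reward is $R(z)=\sum_tR_t(y_t)$, and its forward operator is
$$M_z=T_{h'-1,a_{h'-1}}D_{h'-1,y_{h'-1}}\cdots T_{h,a_h}D_{h,y_h}.$$
A *prefix* $\tau$ is a window from $h$ of any length $0,\dots,L$. A *plan* is a nonnegative function $\pi$ on prefixes such that
$$\pi(\emptyset)=1,\qquad \sum_a\pi(\tau ya)=\pi(\tau)\quad\text{for every proper prefix $\tau$ and every $y$}.$$
It represents the policy that, after $\tau$ and $y$, plays $a$ with probability $\pi(\tau ya)/\pi(\tau)$. From $s_h=s$, the probability of seeing $z$ and ending in $s'$ is $\pi(z)M_z(s',s)$. Hence every signed vector $\mu$ satisfies
$$\sum_z\pi(z)\|M_z\mu\|_1\le\|\mu\|_1.\tag{2}$$

The *value vector* of a policy started at step $h$ lists its expected remaining reward from each state. If the policy begins with the plan $\pi$, and its continuation after $z$ has value vector $v_z$, then its value vector is
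$$v=\sum_z\pi(z)M_z^\top\big(R(z)\mathbf 1+v_z\big).\tag{3}$$

Write $\sigma_k(M)$ for the $k$-th largest singular value of $M$, taken to be zero if $\operatorname{rank}M<k$. Write $U(M)$ for the span of the leading $k-1$ left singular vectors, or for the column space if the rank is smaller. Every column of $M$ is within Euclidean distance $\sigma_k(M)$ of $U(M)$.

## 3. Forward operators become nearly low rank

**Theorem 4.** Assume $\gamma$-observability in $\ell_p$. Let $k\ge2$ if $p=1$, and $k\ge16/\gamma^2$ if $p=2$. For every plan $\pi$ on $L$ consecutive steps,
$$\sum_z\pi(z)\,\sigma_k(M_z)\le2S\,e^{-r_kL},\qquad r_k=\frac{k\gamma^2}{8(k\gamma+4)} .$$

The proof uses a potential. For a matrix $X$ with rows $x_s\in\mathbb R^k$, put
$$\Phi(X)=\inf\Big\{\sum_s\|Gx_s\|_2:\ G\in\mathbb R^{k\times k},\ |\det G|=1\Big\}.$$
This is positively homogeneous, is unchanged by $X\mapsto XG^\top$ when $|\det G|=1$, and vanishes when $\operatorname{rank}X<k$. By the triangle inequality,
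$$\Phi(TX)\le\Phi(X)\quad\text{for every column-stochastic }T.\tag{4}$$
For positive semidefinite $\rho$, the AM–GM inequality and diagonalization give
$$\inf_{|\det G|=1}\operatorname{tr}(G\rho G^\top)=k(\det\rho)^{1/k}.\tag{5}$$

**Lemma 5.** Under the hypotheses of Theorem 4, $\sum_y\Phi(D_{h,y}X)\le(1-r_k)\Phi(X)$ for all $h$ and $X$.

*Proof.* We drop the index $h$. If $\operatorname{rank}X<k$, both sides vanish. Otherwise $G\mapsto\sum_s\|Gx_s\|_2$ is a norm, so the infimum is attained. By invariance and homogeneity, we may assume that $G=I$ is optimal and $\Phi(X)=1$.

Write $x_s=\nu_su_s$, where $\nu$ is a probability vector and each $u_s$ is a unit vector. Differentiating along $G=e^{tE}$ gives $\sum_s\nu_su_s^\top Eu_s=0$ for every symmetric traceless $E$. Therefore
$$\sum_s\nu_su_su_s^\top=I/k.\tag{6}$$
Define
$$c_y=\sum_sQ(y\mid s)\nu_s,\qquad \rho_y=\frac1{c_y}\sum_sQ(y\mid s)\nu_su_su_s^\top,\qquad d_y=\|\rho_y-I/k\|_F .$$
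We discard any $y$ with $c_y=0$, since then $D_yX=0$. The $c_y$ sum to one, and each $\rho_y$ has trace one.

*Step 1: the potential drops when $d_y$ is large.* By Cauchy–Schwarz,
$$\sum_sQ(y\mid s)\nu_s\|Gu_s\|_2\le c_y\big(\operatorname{tr}G\rho_yG^\top\big)^{1/2}.$$
Let $\lambda_1,\dots,\lambda_k$ be the eigenvalues of $\rho_y$. By (5) and AM–GM,
$$\frac{\Phi(D_yX)}{c_y}\le\sqrt k\prod_j\lambda_j^{1/(2k)}\le\frac1{\sqrt k}\sum_j\sqrt{\lambda_j}=1-\frac12\sum_j\big(\sqrt{\lambda_j}-k^{-1/2}\big)^2 .$$
We have $(\sqrt{\lambda_j}+k^{-1/2})^2\le2\lambda_j+2/k\le2d_y+4/k$. So the last sum is at least $d_y^2/(2d_y+4/k)$, and
$$\Phi(D_yX)\le c_y\big(1-\psi(d_y)\big),\qquad\psi(d)=\frac{kd^2}{4(kd+2)} .$$
The function $\psi$ is convex and increasing on $[0,\infty)$, and $\psi(\gamma/2)=r_k$. By Jensen's inequality, it remains to prove $\sum_yc_yd_y\ge\gamma/2$.

*Step 2, for $p=1$.* Let $Z$ be a $k\times k$ standard Gaussian matrix, and put $v_s=\nu_s\langle Z,u_su_s^\top-I/k\rangle$. By (6), the coordinates of $v$ sum to zero. Also $(Qv)_y=c_y\langle Z,\rho_y-I/k\rangle$. Take expectations in $\|Qv\|_1\ge\gamma\|v\|_1$, using $\mathbb E|\langle Z,E\rangle|=\sqrt{2/\pi}\,\|E\|_F$. This gives
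$$\sum_yc_yd_y\ge\gamma\sum_s\nu_s\|u_su_s^\top-I/k\|_F=\gamma\sqrt{1-1/k}\ge\gamma/2 .$$

*Step 2, for $p=2$.* Let $N=\operatorname{diag}(\nu)$. Since $\langle u_su_s^\top,u_tu_t^\top\rangle\ge0$, the number $c_y\|\rho_y\|_F$ is at least the Euclidean norm of row $y$ of $QN$. The sum of these row norms is at least the nuclear norm $\|QN\|_*$.

Let $P$ be the orthogonal projection onto $\nu^\perp$. Every vector $NPx$ has coordinate sum zero, so $\|QNPx\|_2\ge\gamma\|NPx\|_2$. Thus each singular value of $QNP$ is at least $\gamma$ times the corresponding one of $NP$, and
$$\|QN\|_*\ge\|QNP\|_*\ge\gamma\|NP\|_*\ge\gamma\operatorname{tr}(NP)\ge\gamma(1-\max_s\nu_s).$$
By (6), $\nu_s\le1/k$ for all $s$. Hence $\sum_yc_yd_y\ge\gamma(1-1/k)-k^{-1/2}\ge\gamma/2$. ∎

*Proof of Theorem 4.* By (4), Lemma 5 and the definition of a plan,
$$\sum_{y,a}\pi(\tau ya)\Phi(M_{\tau ya}X)\le(1-r_k)\pi(\tau)\Phi(M_\tau X).$$
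Iterating gives, for every $X$,
$$\sum_z\pi(z)\Phi(M_zX)\le e^{-r_kL}\Phi(X).\tag{7}$$

Now let $X$ have independent standard Gaussian entries, so that $\mathbb E\Phi(X)\le S\sqrt k$. Let $M$ have rank at least $k$, and let the columns of $V$ be its leading $k$ right singular vectors. Then $M^\top M\succeq\sigma_k(M)^2VV^\top$. A sum of row norms dominates the Frobenius norm, so (5) gives
$$\Phi(MX)\ge\sqrt k\,\det(X^\top M^\top MX)^{1/(2k)}\ge\sqrt k\,\sigma_k(M)\,|\det V^\top X|^{1/k}.$$
The matrix $V^\top X$ is standard Gaussian. By Gram–Schmidt, $|\det V^\top X|$ is a product of chi variables $\chi_1,\dots,\chi_k$. Jensen's inequality gives
$$\mathbb E|\det V^\top X|^{1/k}\ge\exp(\mathbb E\log\chi_1)=0.529\ldots>1/2.$$
So $\mathbb E\Phi(MX)\ge\sqrt k\,\sigma_k(M)/2$ for every $M$. Taking expectations in (7) finishes the proof. ∎

The case $k=2$ determines the rate of ordinary filter stability.

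**Corollary 6.** Let $p=1$, and let $b,b'$ be distributions on $\mathcal S_h$ with $b\le Cb'$. Draw $s_h\sim b$ and run any policy for $L$ steps. The posteriors $b_z,b'_z$ of $s_{h+L}$, computed from the priors $b,b'$, satisfy
$$\mathbb E\|b_z-b'_z\|_1\le\sqrt{8C}\,e^{-\gamma^2L/24}.$$

*Proof.* Take $X=[\,b\ \ b'\,]$, so that $\Phi(X)\le2$. Let $\mu=M_zb$ and $\mu'=M_zb'$ have masses $c>0$ and $c'$. Hadamard's inequality, applied to each pair of rows after multiplication by $G$, gives
$$cc'\|b_z-b'_z\|_1\le\sum_{s,t}|\mu_s\mu'_t-\mu'_s\mu_t|\le\Phi(M_zX)^2 .$$
Since $c\le Cc'$ and $\|b_z-b_z'\|_1\le2$, we get $c\|b_z-b_z'\|_1\le\sqrt{2C}\,\Phi(M_zX)$. Multiply by $\pi(z)$, sum over $z$, and use (7) with $r_2\ge\gamma^2/24$. ∎

The order $\gamma^2$ cannot be improved (see also [2]). Take a fixed hidden bit, each observation of which is flipped with probability $(1-\gamma)/2$. Let $P_0,P_1$ be the two laws of $L$ observations. For $b$ a point mass and $b'$ uniform, the expected error is
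$$\sum\frac{2P_0P_1}{P_0+P_1}\ge\sum\min(P_0,P_1)\ge\tfrac12\Big(\sum\sqrt{P_0P_1}\Big)^2=\tfrac12(1-\gamma^2)^L .$$

## 4. Planning

From now on $k=\lceil(4/\gamma)^p\rceil$, so that $r_k\ge\gamma/16$. Cut the horizon at $1=h_1<\dots<h_{m+1}=H+1$ into *blocks* of length $L$, the last possibly shorter. For every block and every plan on it,
$$\sum_z\pi(z)\sigma_k(M_z)\le\theta:=2Se^{-\gamma L/16}.\tag{8}$$
For the last block this holds because each $M_z$ has a single row.

**Lemma 7 (representatives).** Let $\mathcal C\subseteq[-1,1]^d$ be a linear image of the feasible set of a linear program. Let $U\subseteq\mathbb R^d$ be a subspace of dimension less than $k$, and let $0<\eta\le1$. By solving at most $(3d/\eta)^k$ linear programs, one can find at most that many points of $\mathcal C$ with the following property. For each $w\in\mathcal C$, one of these points $w'$ satisfies
$$|\langle w-w',x\rangle|\le\eta\|x\|_2+2\sqrt d\,\operatorname{dist}(x,U)\qquad\text{for all }x.\tag{9}$$

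*Proof.* In an orthonormal basis of $U$, the projection of $\mathcal C$ has coordinates in $[-\sqrt d,\sqrt d]$. Cut this box into cubes of side $\eta/\sqrt d$. For each cube, find a point of $\mathcal C$ that projects into it, if there is one. If $w$ and $w'$ share a cube, the projection of $w-w'$ onto $U$ has norm at most $\eta$. Also $\|w-w'\|_2\le2\sqrt d$. Splitting $x$ along $U$ and $U^\perp$ gives (9). ∎

Our policies are *controllers*, with finite node sets $\Gamma_1,\dots,\Gamma_{m+1}$. The first and last sets are singletons. A node of $\Gamma_i$, for $i\le m$, holds a plan $\pi$ for block $i$ and weights
$$\lambda(z,q)\ge0\quad(q\in\Gamma_{i+1}),\qquad\sum_q\lambda(z,q)=\pi(z).\tag{10}$$
The controller follows $\pi$ and, after the window $z$, moves to node $q$ with probability $\lambda(z,q)/\pi(z)$.

*Proof of Theorem 2 and of its $\ell_2$ version.* Divide the rewards by $H$. Put $\eta=\varepsilon/(4H^2)$, and choose $L=O(\gamma^{-1}\log(SH/\varepsilon))$ so that $2\sqrt S\,\theta\le\eta$.

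We build the controller backwards, starting from $\mathcal C_{m+1}=\{0\}$ and a terminal node of value $0$. Given $\Gamma_{i+1}$ with value vectors $v_q$, let $\mathcal C_i$ be the set of all vectors
$$\sum_{z,q}\lambda(z,q)M_z^\top\big(R(z)\mathbf 1+v_q\big),$$
where $\pi$ is a plan and $\lambda$ satisfies (10). For $i\ge2$, apply Lemma 7 to $\mathcal C_i$ and $U(M_z)$ for every window $z$ of block $i-1$. The resulting points, each with its $(\pi,\lambda)$, form $\Gamma_i$. The initial node is a maximizer of the scalar set $\mathcal C_1$.

We claim that every value vector $v$ at step $h_i$ is within $2\eta(m+1-i)$ of $\mathcal C_i$ in the supremum norm. This is trivial for $i=m+1$.

For smaller $i$, write $v$ as in (3). By induction, choose $v'_z\in\mathcal C_{i+1}$ within $2\eta(m-i)$ of $v_z$. Let $q(z)$ be the representative of $v'_z$ for $U(M_z)$, and put $\lambda(z,q(z))=\pi(z)$. The corresponding point of $\mathcal C_i$ differs from $v$ in coordinate $s$ by
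$$\Big|\sum_z\pi(z)\langle v_z-v_{q(z)},M_ze_s\rangle\Big|\le2\eta(m-i)+\eta+2\sqrt S\,\theta,$$
by (2), (9) and (8). This proves the claim.

Taking $i=1$ and undoing the scaling shows that the controller is $\varepsilon/2$-optimal. Each node set has size at most $(AY)^L(3S/\eta)^k$. The running time is polynomial in this number and the input length, which gives the stated bounds. Section 6 treats numerical precision. ∎

## 5. Learning

The learner never estimates $Q_h$ or $T_{h,a}$. It represents value vectors by functions of the current observation, called *labels*. It keeps short lists of empirical linear constraints that the true labels satisfy, computes an optimistic controller consistent with these lists, and tests it. A failed test supplies new constraints.

We first assume that the reward functions are known. Section 5.6 removes this assumption.

### 5.1 Two lemmas

Put $K=\lceil3\sqrt Y/\gamma\rceil$.

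**Lemma 8 (labels exist).** For every $f\in\mathbb R^{\mathcal S_h}$ there is $w\in\mathbb R^Y$ with $Q_h^\top w=f$ and $\|w\|_\infty\le K\|f\|_\infty$.

*Proof.* For either $p$, vectors of sum zero satisfy $\|Q_hv\|_1\ge\gamma S^{-1/2}\|v\|_1$. If $v$ has sum $c$, then $|c|\le\|Q_hv\|_1$. Applying the first inequality to $v-ce_1$ gives
$$\|v\|_1\le|c|+\frac{\sqrt S}\gamma\big(\|Q_hv\|_1+|c|\big)\le\frac{3\sqrt S}{\gamma}\|Q_hv\|_1 .$$
So $Q_h$ is injective and $S\le Y$. The functional $Q_hv\mapsto\langle f,v\rangle$ has norm at most $K\|f\|_\infty$ on a subspace of $\ell_1^Y$. Extend it by the Hahn–Banach theorem. ∎

**Lemma 9 (elimination).** Let $0<\Delta\le1$, and let $B\ge8d/\Delta$ be an integer. Let $N_1,N_2,\dots$ be $d\times d$ matrices with entries in $[-1,1]$. Suppose that $|\operatorname{tr}N_t|\ge\Delta$ for all $t$, and that for $s<t$ all entries of $N_tN_s$ are at most $B^{-4}$ in absolute value. Then the sequence has fewer than $B^2$ terms.

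*Proof.* Suppose it has $B^2$ terms. Put $\Sigma_t=\sum_{s<t}N_sN_s^\top$ and $\Lambda_t=\Sigma_t+B^{-2}I$. Then
$$\|N_t\Sigma_t^{1/2}\|_F^2=\sum_{s<t}\|N_tN_s\|_F^2\le d^2B^{-6},\qquad\|\Sigma_t^{1/2}\Lambda_t^{-1}\|_F\le\|\Lambda_t^{-1/2}\|_F\le B\sqrt d .$$
Insert $I=\Sigma_t\Lambda_t^{-1}+B^{-2}\Lambda_t^{-1}$ into the trace and apply Cauchy–Schwarz:
$$\Delta\le|\operatorname{tr}N_t|\le\frac{d^{3/2}}{B^2}+\frac{\sqrt d}B\|\Lambda_t^{-1/2}N_t\|_F\le\frac\Delta8\big(1+\|\Lambda_t^{-1/2}N_t\|_F\big).$$
Hence $\|\Lambda_t^{-1/2}N_t\|_F\ge1$, and
$$\det\Lambda_{t+1}/\det\Lambda_t\ge1+\|\Lambda_t^{-1/2}N_t\|_F^2\ge2.$$
Every $\Sigma_t$ has operator norm at most $B^2d^2$. So $2^{B^2}\le(1+B^4d^2)^d\le B^{6d}$. This is false, since $6d<B$ and $\log_2B<B$. ∎

### 5.2 Parameters

Divide all rewards by $2K^2H$. Total rewards then lie in $[0,1/(2K^2)]$, and the target accuracy becomes $\varepsilon_0=\varepsilon/(2K^2H)$. Let $d=Y+AY^2$, and define, in this order,
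$$\Delta_1=\frac{\varepsilon_0}{5H},\qquad B_1=\lceil8Y/\Delta_1\rceil,\qquad\kappa_1=B_1^{-4},\qquad J=YB_1^2,$$
$$\eta=\frac{\kappa_1}{5Y},\qquad\omega=\frac{\eta}{12KJ},\qquad L=\Big\lceil\frac{16}\gamma\ln\frac{4YJ}\eta\Big\rceil,$$
$$\Delta_2=\frac\omega{2AH},\qquad B_2=\lceil8d/\Delta_2\rceil,\qquad\kappa_2=B_2^{-4}.$$
All these numbers and their inverses are bounded by a fixed polynomial in $AYH/(\gamma\varepsilon)$. Moreover,
$$\kappa_2\le\Delta_2\le\omega\le\eta\le\Delta_1,\qquad J\theta\le\eta/2,\qquad L=O\big(\gamma^{-1}\log(YH/(\gamma\varepsilon))\big).$$

### 5.3 Lists and tests

A *probe* for step $t$ is a randomized procedure that plays steps $1,\dots,t-1$ and outputs a weight $\phi\in[-1,1]$ before seeing $y_t$. Its *measure* is the signed vector $\mu=\mathbb E[\phi\,e_{s_t}]$, which satisfies $\|\mu\|_1\le1$. The learner can rerun a probe but does not know its measure.

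Suppose that the action $a_t$ is chosen uniformly at random. Define
$$\xi_t=\big(A^{-1}e_{y_t},\ e_{(y_t,a_t,y_{t+1})}\big)\in[0,1]^d,$$
and let $\Xi_t$ be the matrix with columns $\mathbb E[\xi_t\mid s_t=s]$. The learner keeps two kinds of lists, all initially empty.

| List | Step | Statistic $\xi$ | Threshold $\Delta$ | Tolerance $\kappa$ |
|---|---|---|---|---|
| $\mathcal F_i\subset\mathbb R^Y$, for $i\le m$ | $h_i$ | $e_{y_{h_i}}$ | $\Delta_1$ | $\kappa_1$ |
| $\mathcal E_t\subset\mathbb R^d$, for $t\le H$ | $t$ | $\xi_t$ | $\Delta_2$ | $\kappa_2$ |

A *test* against a list takes a procedure that plays up to the list's step and outputs a vector $g$ before seeing that step's observation. We require that, for every outcome,
$$\|g\|_\infty\le1,\qquad|\langle g,x\rangle|\le\kappa\quad\text{for all $x$ currently in the list}.\tag{11}$$
The test runs the procedure on $n_0$ fresh episodes, measures $\xi$ in each, and forms the empirical mean $N$ of $\xi g^\top$. It *fires* if $|\operatorname{tr}N|\ge\Delta$. In that case all columns of $N$ are added to the list, and column $j$ is stored with the probe $\phi=g_j$.

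If $N'$ was added to the same list earlier, then (11) shows that all entries of $NN'$ are at most $\kappa$ in absolute value. By Lemma 9, each $\mathcal F_i$ is enlarged fewer than $B_1^2$ times, and each $\mathcal E_t$ fewer than $B_2^2$ times. In particular $|\mathcal F_i|\le J$. These bounds are deterministic.

Call a test *accurate* if the absolute errors of the entries of $N$ sum to at most $\kappa_2$. **Until Section 5.6, assume that all tests are accurate.** Then each stored vector $x$, whose probe has measure $\mu_x$, satisfies
$$\|x-Q_{h_i}\mu_x\|_1\le\kappa_2\quad(x\in\mathcal F_i),\qquad\|x-\Xi_t\mu_x\|_1\le\kappa_2\quad(x\in\mathcal E_t).\tag{12}$$
Also, a test that does not fire certifies that $|\mathbb E\langle g,\xi\rangle|\le2\Delta$.

### 5.4 Labelled plans and audits

Fix a block from $h$ to $h'$. Given a plan $\pi$ and a vector $W_\tau\in\mathbb R^Y$ for every prefix $\tau$, define for each proper prefix
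$$G_\tau=\Big(W_\tau,\ \big(-W_{\tau ya}(y')\big)_{y,a,y'}\Big)\in\mathbb R^d .$$
We call $(\pi,W)$ a *labelled plan* if

- $\|W_\tau\|_\infty\le\pi(\tau)$ for every prefix $\tau$, and
- $|\langle G_\tau,x\rangle|\le\kappa_2\,\pi(\tau)$ for every proper prefix $\tau$ of length $t-h$ and every $x\in\mathcal E_t$.

These constraints are jointly linear in $(\pi,W)$.

When $\pi(\tau)>0$, write $\bar W_\tau=W_\tau/\pi(\tau)$ and $\bar G_\tau=G_\tau/\pi(\tau)$. Both have entries in $[-1,1]$. Expanding the definition of $\xi_t$ gives, for every state $s$,
$$A\,\langle\bar G_\tau,\Xi_te_s\rangle=\mathbb E\big[\bar W_\tau(y_t)-\bar W_{\tau y_ta_t}(y_{t+1})\ \big|\ s_t=s\big].\tag{13}$$
On the right, $a_t$ is drawn according to $\pi$ after $\tau$ and $y_t$.

**Lemma 10 (true labels are feasible).** For every plan $\pi$ and all vectors $f_z\in[-1/K,1/K]^Y$, there is a labelled plan $(\pi,W)$ with $W_z=\pi(z)f_z$ for every full window $z$ and
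$$Q_h^\top W_\emptyset=\sum_z\pi(z)M_z^\top Q_{h'}^\top f_z .$$

*Proof.* Set $W_\tau=0$ if $\pi(\tau)=0$. Otherwise let $v_\tau(s)$ be the expectation of $f_z(y_{h'})$ when $\pi$ is continued from the prefix $\tau$ and the state $s_t=s$. Then $\|v_\tau\|_\infty\le1/K$. By Lemma 8, choose $\bar W_\tau\in[-1,1]^Y$ with $Q_t^\top\bar W_\tau=v_\tau$, taking $\bar W_z=f_z$ for full windows.

The right side of (13) vanishes by the tower property, so $\Xi_t^\top\bar G_\tau=0$. By (12), $|\langle\bar G_\tau,x\rangle|\le\kappa_2$ for all $x\in\mathcal E_t$. The displayed formula is the definition of $v_\emptyset$. ∎

Consider a procedure that plays up to step $h$, chooses a weight $\phi\in[-1,1]$ and a labelled plan before seeing $y_h$, and then follows that plan. Let $\tau_t$ be the prefix reached at step $t$. To *audit* the procedure means to test $g=\phi\,\bar G_{\tau_t}$ against $\mathcal E_t$, separately for each step $t$ of the block. Condition (11) holds by the definition of a labelled plan.

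Conditioning on the past and on $s_t$, (13) gives
$$\mathbb E\big[\phi\,(\bar W_{\tau_t}(y_t)-\bar W_{\tau_{t+1}}(y_{t+1}))\big]=A\,\mathbb E\langle g,\xi_t\rangle .$$
The left sides telescope over $t$. So if no test of the audit fires,
$$\big|\mathbb E\big[\phi\,(W_\emptyset(y_h)-\bar W_z(y_{h'}))\big]\big|\le2AH\Delta_2=\omega.\tag{14}$$

### 5.5 The algorithm and its correctness

The algorithm runs in rounds of three phases. **Whenever a test fires, the round ends and a new round begins with the enlarged list.**

**Phase 1: find the subspaces.** For every block $i$ and every $x\in\mathcal F_i$, solve the linear program
$$\mathrm{opt}_x=\max\{\langle W_\emptyset,x\rangle:\ (\pi,W)\text{ is a labelled plan with }W_z=0\text{ for all full windows }z\}.$$
It is bounded, and it is feasible because $W=0$ is allowed. Audit the probe of $x$ followed by a maximizer.

By linear programming duality, the optimal multipliers $F_x(z)\in\mathbb R^Y$ of the constraints $W_z=0$ satisfy
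$$\langle W_\emptyset,x\rangle-\sum_z\langle W_z,F_x(z)\rangle\le\mathrm{opt}_x\qquad\text{for all labelled plans}.\tag{15}$$
Let $F(z)$ be the matrix with columns $F_x(z)$ for $x\in\mathcal F_i$, and put $U_z=U(F(z))$. If the list is empty, put $U_z=\{0\}$.

**Phase 2: plan optimistically.** Each node $q$ carries a label $w_q\in\mathbb R^Y$. The terminal node has label $0$, and $\mathcal C_{m+1}=\{0\}$.

Given $\Gamma_{i+1}$, a *candidate* for block $i$ consists of a labelled plan $(\pi,W)$, weights $\lambda$ as in (10), and a label $w$, subject to
$$\|w\|_\infty\le\frac1{2K},\qquad W_z=\sum_q\lambda(z,q)\big(R(z)\mathbf 1+w_q\big),\qquad|\langle w-W_\emptyset,x\rangle|\le\kappa_1\tag{16}$$
for all full windows $z$ and all $x\in\mathcal F_i$. All constraints are linear. Let $\mathcal C_i$ be the set of labels of candidates.

For $i\ge2$, apply Lemma 7 to $\mathcal C_i$ and $U_z$ for every window $z$ of block $i-1$. The resulting candidates form $\Gamma_i$. The initial node $q_1$ is a candidate for block 1 that maximizes $w(y_*)$. If some $\mathcal C_i$ is empty, abort.

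**Phase 3: check the controller.** For each $i$, run the controller up to step $h_i$, and let $(\pi,W,\lambda,w)$ be its random current node. Test $g=(w-W_\emptyset)/2$ against $\mathcal F_i$. This satisfies (11) by (16). Also audit the controller on block $i$, with $\phi=1$. If no test fires, output the controller.

We analyze the three phases in turn. For block $i$, write $h=h_i$, $h'=h_{i+1}$ and $F^*_x(z)=Q_{h'}M_z\mu_x$.

**Lemma 11 (the subspaces are accurate).** If Phase 1 completes, then for every block $i$, every $x\in\mathcal F_i$ and every plan $\pi$,
$$\sum_z\pi(z)\operatorname{dist}(F^*_x(z),U_z)\le\eta .$$

*Proof.* For the audited maximizer, (14) gives $|\langle W_\emptyset,Q_h\mu_x\rangle|\le\omega$. By (12), $\mathrm{opt}_x\le2\omega$.

Now fix any plan $\pi$, and apply Lemma 10 with $f_z=K^{-1}\operatorname{sign}(F_x^*(z)-F_x(z))$. By (12), the resulting labelled plan has
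$$\langle W_\emptyset,x\rangle\ge\sum_z\pi(z)\langle f_z,F_x^*(z)\rangle-\kappa_2 .$$
Substituting in (15) gives
$$\sum_z\pi(z)\|F^*_x(z)-F_x(z)\|_1\le3K\omega .$$
Put $\beta_z=\sum_{x\in\mathcal F_i}\|F^*_x(z)-F_x(z)\|_1$. Then $\sum_z\pi(z)\beta_z\le3KJ\omega=\eta/4$.

The matrix $F^*(z)$ with columns $F_x^*(z)$ is the product of $Q_{h'}$, $M_z$ and the matrix with columns $\mu_x$. The outer factors have operator norms at most $\sqrt Y$ and $\sqrt J$. Since $Y\le J$, we get $\sigma_k(F^*(z))\le J\sigma_k(M_z)$. Also $\|F(z)-F^*(z)\|_{\mathrm{op}}\le\beta_z$. By Weyl's inequality,
$$\operatorname{dist}(F_x^*(z),U_z)\le\beta_z+\sigma_k(F(z))\le2\beta_z+J\sigma_k(M_z).$$
Multiply by $\pi(z)$ and sum. By (8), the total is at most $\eta/2+J\theta\le\eta$. ∎

**Lemma 12 (optimism).** Suppose Phase 1 completes. For every value vector $v$ at step $h_i$, there is $w\in\mathcal C_i$ with $Q_{h_i}^\top w=v$. In particular, Phase 2 does not abort, and $w_{q_1}(y_*)\ge V^*$.

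*Proof.* We use backward induction, the case $i=m+1$ being trivial. Write $v$ as in (3). Since $\|v\|_\infty\le1/(2K^2)$, Lemma 8 gives $w$ with $Q_h^\top w=v$ and $\|w\|_\infty\le1/(2K)$.

By induction, there are $w^z\in\mathcal C_{i+1}$ with $Q_{h'}^\top w^z=v_z$. Let $q(z)$ be the representative of $w^z$ for $U_z$, and put $\lambda(z,q(z))=\pi(z)$. The vectors $f_z=R(z)\mathbf 1+w_{q(z)}$ lie in $[-1/K,1/K]^Y$. Let $(\pi,W)$ be the labelled plan that Lemma 10 gives for them.

Only the last condition in (16) remains to be checked. For $x\in\mathcal F_i$, (3) and Lemma 10 give
$$\langle w-W_\emptyset,Q_h\mu_x\rangle=\sum_z\pi(z)\langle w^z-w_{q(z)},F^*_x(z)\rangle .$$
By (9), (2) and Lemma 11, this is at most $\eta+2\sqrt Y\eta$ in absolute value. By (12), replacing $Q_h\mu_x$ with $x$ costs at most $2\kappa_2$. The total is at most $5Y\eta=\kappa_1$, so $w\in\mathcal C_i$.

The final assertion follows because $Q_1^\top w=w(y_*)$. ∎

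**Lemma 13 (soundness).** A controller output in Phase 3 has value at least $V^*-\varepsilon_0$.

*Proof.* Let $q_i$ be the controller's node at step $h_i$, let $W$ belong to that node, and let $z$ be the window seen in block $i$. The test against $\mathcal F_i$ and the audit (14) give
$$\mathbb E\,w_{q_i}(y_{h_i})\le\mathbb E\,W_\emptyset(y_{h_i})+4\Delta_1\le\mathbb E\,\bar W_z(y_{h_{i+1}})+5\Delta_1 .$$
Given $q_i$ and $z$, the next node is drawn independently of $y_{h_{i+1}}$. So (16) gives
$$\mathbb E\,\bar W_z(y_{h_{i+1}})=\mathbb E\,R(z)+\mathbb E\,w_{q_{i+1}}(y_{h_{i+1}}).$$
Summing over $i$ shows that $w_{q_1}(y_*)$ exceeds the controller's value by at most $5H\Delta_1=\varepsilon_0$. Now apply Lemma 12. ∎

### 5.6 Proof of Theorem 1 and of its $\ell_2$ version

**Episodes.** Every round except the last enlarges a list. By Section 5.3, there are at most $1+H(B_1^2+B_2^2)$ rounds. Each round performs at most $H(J+2)$ tests. So the total number of tests is bounded by a polynomial $n_1$ in $AYH/(\gamma\varepsilon)$.

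Given the past, each test averages independent matrices with at most $d^2$ entries, all in $[-1,1]$. Take
$$n_0=\big\lceil2d^4\kappa_2^{-2}\ln(2d^2n_1/\delta)\big\rceil .$$
By Hoeffding's inequality and a union bound, all tests are accurate with probability at least $1-\delta$. On that event, Lemmas 12 and 13 show that the algorithm outputs an $\varepsilon$-optimal policy for the unscaled rewards. It uses at most $n_0n_1$ episodes.

**Time.** Each node set has size at most $(AY)^L(3Y/\eta)^k$. The number and size of the linear programs are polynomial in this quantity and in $AYH/(\gamma\varepsilon)$. So is the cost of running a probe, which only requires running a controller stored from an earlier round.

If $H>1/\gamma$, then $L=O(\gamma^{-1}\log(YH/\varepsilon))$ and $(3Y/\eta)^k=(YH/\varepsilon)^{O(\gamma^{-p})}$. This gives the stated bounds for both values of $p$.

If $H\le1/\gamma$, there is a single block and Lemma 7 is not used. The time is then $(AY)^{O(H)}\operatorname{poly}(1/\gamma,1/\varepsilon,\log(1/\delta))$, which is within the same bounds.

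**Unknown rewards.** In [3] the learner sees only the rewards it receives. Let $\hat R_h(y)$ be the true reward if it has been recorded, and $1$ otherwise. Run the algorithm on $\hat R$ with accuracy $\varepsilon/2$ and failure probability $\delta'=\delta/(2HY+2)$. Then run its output for $\lceil(2H/\varepsilon)\ln(1/\delta')\rceil$ episodes. If an unrecorded pair $(h,y)$ appears, record its reward and start again. Otherwise return the policy.

There are at most $HY+1$ runs. With probability at least $1-\delta$, the returned policy is $\varepsilon/2$-optimal for $\hat R$ and meets an unrecorded pair with probability at most $\varepsilon/(2H)$. Its values under $R$ and $\hat R$ then differ by at most $\varepsilon/2$. Since $\hat R\ge R$, it is $\varepsilon$-optimal for $R$.

This proves Theorem 1 and, together with Section 4, Theorem 3. ∎

## 6. Numerical precision

Rational linear programs and their duals can be solved exactly in polynomial time. Two further adjustments make the running times valid as bit complexities.

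First, in place of $U(M)$, use a rational subspace of the same dimension whose distance from each column is at most $\sigma_k(M)+\eta(AY)^{-2L}$. An approximate singular value decomposition finds one in polynomial time. This adds at most $\eta(AY)^{-L}$ to each weighted sum of distances over windows.

Second, before storing a representative from Lemma 7, round its coordinates toward zero on a fixed dyadic grid of spacing at most $\eta/Y$. This prevents bit lengths from growing from block to block, and replaces $\eta$ by $2\eta$ in (9).

The parameters leave room for both changes. In Section 4, stored vectors underestimate the nodes' true values and the loss per block is at most $4\eta$, so the controller is still $\varepsilon$-optimal. In Lemma 12, the total error is still below $5Y\eta$. In Phase 3, the tested vector satisfies $|\langle g,x\rangle|\le(\kappa_1+\eta)/2\le\kappa_1$, so (11) still holds.
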